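\documentclass[10pt]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\vr}{vr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\title{Unit distance graphs with chromatic number $2.486^d$\\ and arbitrary girth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How large can the chromatic number of a unit distance graph in $\R^d$ be if the graph has no short cycles? Buci\'c and Davies obtained the lower bound $(1.074+o(1))^d$, and recent theorems of Davies and of Tomon together raise the base to $2$. The base cannot exceed $3\sqrt3/2=2.598\ldots$.

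We prove that there are faithful unit distance graphs in $\R^d$ of arbitrarily large girth with chromatic number at least $(2.4868+o(1))^d$. This also improves the lower bound on the chromatic number of $\R^d$ itself, and the upper bound on the density of sets avoiding unit distances. We show that a density bound with base $2.515$ would already beat the linear programming bound for sphere packing.
\end{abstract}

\section{Introduction}

A \emph{unit distance graph} in $\R^d$ is a graph whose vertices are distinct points of $\R^d$ and whose edges all have length one. It is \emph{faithful} if every two vertices at distance one are adjacent. The Hadwiger--Nelson problem asks for the largest chromatic number $\chi(\R^d)$ of such a graph. Frankl and Wilson \cite{FW} showed that it grows exponentially with $d$.

In 1975 Erd\H{o}s \cite{Erdos} asked what happens when short cycles are forbidden. In the plane, O'Donnell \cite{OD} found $4$-chromatic examples of arbitrarily large girth. In high dimensions, Kupavskii \cite{Kup} proved an exponential lower bound whose base depends on the girth. Buci\'c and Davies \cite{BD} removed this dependence and obtained the bound $(1.074+o(1))^d$.

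Two theorems from 2026 turn this into a question about measurable sets. Let $m_1=m_1(\R^d)$ be the supremum of the upper densities of measurable subsets of $\R^d$ with no two points at distance one.
\begin{itemize}
\item Davies \cite[Theorem 1.1]{D1} proved that for $d\ge4$ the infimum of the independence ratios of finite unit distance graphs in $\R^d$ equals $m_1$.
\item Tomon \cite[Theorem 1.3]{Tomon} proved that if $d\ge2$ and some unit distance graph in $\R^d$ has chromatic number $r$, then for every $g$ so does some faithful unit distance graph in $\R^d$ of girth at least $g$.
\end{itemize}
Davies also showed that $m_1\le(2+o(1))^{-d}$. As noted in \cite{AKKR}, this gives graphs of arbitrary girth and chromatic number $(2+o(1))^d$, which is the best bound in the literature. In the other direction, Hoffman \cite{Hoff} proved that $\chi(\R^d)\le(3\sqrt3/2+o(1))^d$. A short proof in \cite{D2} also gives
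\begin{equation}\label{eq:lower}
m_1\ge\tfrac14\big(3\sqrt3/2\big)^{-d}.
\end{equation}
Davies \cite{D1} conjectured that one of the bases $2$ and $3\sqrt3/2=2.598\ldots$ is correct. We rule out the first and close four fifths of the gap between them.

For $0<s<1$ define the Kabatiansky--Levenshtein exponent
\[
H(s)=(1+\beta)\log(1+\beta)-\beta\log\beta,\qquad \beta=\tfrac12\big((1-s^2)^{-1/2}-1\big),
\]
where logarithms are natural. Then $H(1/3)=0.136807\ldots$, and we set
\[
C_*=\sqrt3\,e^{-H(1/3)}+\sqrt{\tfrac43-\tfrac12e^{-2H(1/3)}}=2.4868\ldots.
\]

\begin{thm}\label{main}
For every $g$ there is a faithful unit distance graph in $\R^d$ with girth at least $g$ and chromatic number at least $(C_*+o(1))^d$. The $o(1)$ term does not depend on $g$.
\end{thm}

By the two theorems quoted above, this follows from a density bound.

\begin{thm}\label{density}
$m_1(\R^d)\le(C_*+o(1))^{-d}$.
\end{thm}

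We first reduce to sets with the block structure studied by Keleti, Matolcsi, de Oliveira Filho and Ruzsa \cite{KMOR}, who used the Brunn--Minkowski inequality to bound their density by $2^{-d}$. A \emph{block system} is a finite family of compact sets, called \emph{blocks}, such that each block has diameter at most $1$ and points of different blocks are at distance greater than $1$. Let $\omega_d$ be the volume of the unit ball. The \emph{volume radius} of a set $S$ is $\vr(S)=(\vol(S)/\omega_d)^{1/d}$.

\begin{thm}\label{blocks}
For all large $d$ there is a system of $M$ blocks in a ball of radius $L$, each of volume radius at least $a\ge\sqrt3/4$, such that $L\to\infty$ and $M(a/L)^d\ge e^{-o(d)}m_1$.
\end{thm}

Bounds for spherical codes limit the number of blocks near a point, and this alone gives the base $2.447$. To go further we use the fact that a code exceeding the linear programming bound has exponentially many close pairs per point. Our main new tool, Lemma~\ref{few}, shows that centroids of large subsets of different blocks cannot form that many close pairs.

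In Section~\ref{sec:geo} we deduce Theorem~\ref{density} from Theorem~\ref{blocks}, which we then prove in Section~\ref{sec:ana}. In Section~\ref{sec:con} we discuss what reaching $3\sqrt3/2$ would involve.

\section{A geometric argument}\label{sec:geo}

Write $B_r$ for the ball of radius $r$ about the origin. The Brunn--Minkowski inequality gives $\vr(S+B_r)\ge\vr(S)+r$, and the isodiametric inequality shows that a block has volume radius at most $1/2$. We also use \emph{Rankin's bound} \cite{Rankin}: a ball of radius $1/\sqrt2$ contains at most $d+1$ points with pairwise distances greater than $1$.

A \emph{piece} is a Borel subset of a block with positive volume. Its \emph{variance} is the mean squared distance of its points from its centroid. The next lemma is a form of the Blaschke--Santal\'o inequality.

\begin{lem}\label{couple}
Bounded random vectors $X,Y$ in $\R^d$ with densities at most $1/(\omega_da^d)$ and $1/(\omega_db^d)$ can be coupled so that $\E\ip{X-\E X}{Y}\ge(1-o(1))ab$, where $o(1)$ depends only on $d$.
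\end{lem}
\begin{proof}
Fathi \cite{Fathi} proved that $W_2(\mu,\nu)^2\le2\,\mathrm{Ent}(\mu)+2\,\mathrm{Ent}(\nu)$ whenever $\mu$ has mean zero. Here $W_2$ is the quadratic Wasserstein distance and $\mathrm{Ent}$ is entropy relative to the standard Gaussian measure. Apply this to $X_1=\sqrt d\,(X-\E X)/a$ and $Y_1=\sqrt d\,Y/b$. Their differential entropies are at least $\log(\omega_dd^{d/2})=\frac d2\log(2\pi e)-O(\log d)$. The second moments cancel, so an optimal coupling has $\E\ip{X_1}{Y_1}\ge h(X_1)+h(Y_1)-d\log2\pi\ge d-O(\log d)$.
\end{proof}

Consider two pieces of different blocks with volume radii at least $\alpha-o(1)$, variances at most $w+o(1)$, and centroids $x,x'$. Coupling their uniform measures by Lemma~\ref{couple} and computing the mean squared distance gives
\begin{equation}\label{eq:sep}
|x-x'|^2\ge1-2(w-\alpha^2)-o(1).
\end{equation}

Our second ingredient is the bound of Kabatiansky and Levenshtein \cite{KL}, with the contribution of close pairs retained. This use of their polynomial goes back to Ashikhmin, Barg and Litsyn \cite{ABL}.

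\begin{lem}\label{many}
Fix $0<s<1$ and let $\ell^2=2R^2(1-s)$. If $x_1,\dots,x_n$ lie in a ball of radius $R$ in $\R^d$, then
\[
n\le e^{o(d)}\bigg(e^{H(s)d}+\frac{(1-s^2)^{-d/2}}{n}\sum_{\substack{i\ne j\\|x_i-x_j|\le\ell}}\exp\Big(\frac{sd}{1+s}\Big(1-\frac{|x_i-x_j|^2}{\ell^2}\Big)\Big)\bigg).
\]
\end{lem}
\begin{proof}
Lift the points vertically to a hemisphere of radius $R$ in $\R^{d+1}$. The cosines of the resulting angles satisfy $t_{ij}\le1-|x_i-x_j|^2/(2R^2)$, that is,
\begin{equation}\label{eq:lift}
t_{ij}-s\le(1-s)\big(1-|x_i-x_j|^2/\ell^2\big).
\end{equation}
Let $\mu$ be the law of one coordinate of a uniform point of $\mathbb S^d$. Let $p_k$ be its orthonormal (Gegenbauer) polynomials, and let $s_k$ be the largest zero of $p_k$. Take the least $k$ with $s_k\ge s$. By the asymptotics in \cite{KL}, we have $k/d\to\beta$ and $s_k,s_{k+1}\to s$, and both $p_k(1)^2$ and $p_{k+1}(1)^2$ are $e^{(H(s)+o(1))d}$.

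By interlacing, $P=p_k+p_{k+1}$ has a zero $s^*\in(s_k,s_{k+1})$. The Christoffel--Darboux formula gives
\[
\frac{P(t)}{t-s^*}=\frac{1}{a_kp_k(s^*)}\sum_{j\le k}p_j(s^*)p_j(t),\qquad a_k=\int t\,p_kp_{k+1}\,d\mu\in(0,1].
\]
All coefficients here are positive. Hence $F(t)=P(t)^2/(t-s^*)$ is positive definite on $\mathbb S^d$ and has mean $1/a_k\ge1$, so $\sum_{i,j}F(t_{ij})\ge n^2$. Moreover $F\le0$ on $[-1,s^*]$, $F$ increases on $[s^*,1]$, and $F(1)=e^{(H(s)+o(1))d}$.

Put $t_1=s_{k+1}+d^{-1/4}$ and let $j\in\{k,k+1\}$. As $p_j$ is positive and increasing on $[t_1,1]$,
\[
p_j(t_1)^2\le1/\mu([t_1,1])=e^{o(d)}(1-s^2)^{-d/2}.
\]
The differential equation of $p_j$ shows that $y=p_j'/p_j$ satisfies $(1-t^2)(y^2+y')-dty+j(j+d-1)=0$. Writing $y$ as a sum over the zeros, we see that $y$ decreases on $[t_1,1]$ and that $|y'(t_1)|\le j\sqrt d=o(d^2)$. Since $\beta(1+\beta)=s^2/(4(1-s^2))$, completing the square gives $y(t_1)/d\to s/(2(1-s^2))$. Therefore
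\[
F(t)\le e^{o(d)}(1-s^2)^{-d/2}\exp\Big(\frac{sd(t-s)}{1-s^2}\Big)
\]
on $[t_1,1]$, and by monotonicity on $[s^*,1]$. Now apply \eqref{eq:lift} to the terms with $i\ne j$ and $t_{ij}>s^*$.
\end{proof}

We now bound the number of close pairs from above. The idea comes from Sudakov's minoration. If a piece has many nearby neighbours, then a typical point of it leans towards one of them. We arrange for two neighbouring pieces to lean towards each other at the same time.

\begin{lem}\label{few}
Fix $\alpha>0$, $w\ge\alpha^2$ and $c\ge0$ with $w+c^2/2\le1/16$. Let $P_1,\dots,P_n$ be pieces of distinct blocks of a block system, with volume radii at least $\alpha-o(1)$, variances at most $w+o(1)$, and centroids $x_i$. Then the number of pairs $i\ne j$ with $|x_i-x_j|\le1+c$ is at most
\[
n\,e^{o(d)}\Big(\frac{w+c^2/2}{\alpha^2}\Big)^{d/2}.
\]
\end{lem}
\begin{proof}
Suppose not, and regard the pairs as the edges of a graph. For some $\eps\in(0,1/20)$ and infinitely many $d$, this graph has a subgraph of minimum degree at least $((b+2\eps)/\alpha)^d$, where
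\[
b=\sqrt{w+c^2/2}+\eps\le0.3.
\]
We work in this subgraph. Choose a directed edge $(i,j)$ and a point $U\in B_1$ uniformly and independently, and put $f=x_j-x_i$.

Let $\Lambda$ be the set of multiples of $1/(5d)$ in $[0,8/5]$. For $\lambda\in\Lambda$, let $N_i(\lambda,y)$ count the neighbours $k$ of $i$ with $|y-\lambda(x_k-x_i)|\le1$. We have $N_i(0,U)=\deg i>d^4$. By \eqref{eq:sep} the points $\frac85(x_k-x_i)$ are more than $\sqrt2$ apart, so $N_i(8/5,\cdot)\le d+1$ by Rankin's bound. Let $\lambda$ be the least element of $\Lambda$ with $N_i(\lambda,U+\lambda f)\le d^4$, and set
\[
Y=U+\lambda f,\qquad X=\text{the point of $\overline{P_i}$ nearest to $x_i+bY$},\qquad\Phi=x_i+bY-X,\qquad t=b\lambda|f|.
\]
Ties are broken lexicographically. Define $\lambda',Y',X',\Phi',t'$ in the same way from the reversed edge $(j,i)$ and the same $U$, so that $Y'=U-\lambda'f$.

Let $c_1=\sqrt{c^2+\eps^2}<1$. We claim that with probability $1-o(1)$:
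\begin{enumerate}
\item[(a)] $|\Phi|^2\le t^2-c_1^2/2$;
\item[(b)] $X'$ has distance at least $1/\sqrt2-1/d$ from $X+\R\Phi$.
\end{enumerate}
Condition on $i$. For given values of $j$ and $\lambda$, the joint density of $(j,\lambda,Y)$ at $y$ is at most $1/(\omega_d\deg i)$. It vanishes unless $j$ is counted by $N_i(\lambda,y)$ and $N_i(\lambda,y)\le d^4$. So $Y$ has density $O(d^5)/(\omega_d\deg i)$, and clearly $|Y|\le4$.

For (a), consider
\[
S=\{y\in B_4:\dist(x_i+by,P_i)^2>b^2|y|^2-2b^2+w\}.
\]
Suppose that $\vr(S)\ge(b+\eps)/\alpha$. Lemma~\ref{couple} then couples uniform points $T\in P_i-x_i$ and $y\in S$ so that
\[
\E|by-T|^2\le b^2\E|y|^2-2b(b+\eps)+w+o(1),
\]
contrary to the definition of $S$. Thus $\vr(S)<(b+\eps)/\alpha$, and the bound on $\deg i$ gives $\PP(Y\in S)=o(1)$. Also $\ip Uf\to0$ in probability, so $b^2|Y|^2\le b^2+t^2+o(1)$ with probability $1-o(1)$. Since $b^2-w\ge c^2/2+\eps^2$, we obtain (a).

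For (b), we use the minimality of $\lambda$. Neighbours of $i$ have centroids within distance $3$ of each other, so $Y$ lies in more than $d^4$ of the balls of radius $1+1/d$ about the points $\lambda(x_k-x_i)$. For each value of $\lambda$, this confines $Y$ to a set of volume $O(\omega_d\deg i/d^4)$.

Now fix the values of $\lambda$ and $Y$, which fixes $X$ and $\Phi$. Each possible $j$ determines $U$, and hence a point $X'\in\overline{P_j}$ within distance $4$ of $X$. These points lie in distinct blocks. Those violating (b) are covered by $O(d)$ balls of radius $1/\sqrt2$, so by Rankin's bound there are $O(d^2)$ of them. Therefore (b) fails with probability $O(|\Lambda|d^2/d^4)=o(1)$. This proves the claim.

By symmetry, some outcome satisfies (a) and (b) for both $(i,j)$ and $(j,i)$. Put $Z=X'-X$, so that $|Z|>1$. Define an acute angle $\psi$ by $|Z|\sin\psi=1/\sqrt2-1/d$. We have
\[
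\Phi-\Phi'=Z-(1-b\lambda-b\lambda')f,\qquad b\lambda+b\lambda'<1.
\]
Taking the inner product with $Z/|Z|$ and using (b) gives
\[
(|\Phi|+|\Phi'|)\cos\psi\ge|Z|-|f|+t+t'.
\]
By (a) and the Cauchy--Schwarz inequality, $t\ge|\Phi|\cos\psi+(c_1/\sqrt2)\sin\psi$, and likewise for $t'$. Hence
\[
|f|\ge|Z|+\sqrt2\,c_1\sin\psi=|Z|+\frac{(1-o(1))c_1}{|Z|}\ge1+(1-o(1))c_1>1+c.
\]
This is impossible, since $ij$ is an edge.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{density}]
Take the block systems of Theorem~\ref{blocks}. Pass to a subsequence of dimensions along which $m_1^{1/d}$ tends to its upper limit and $a$ converges. From now on $a\in[\sqrt3/4,1/2]$ denotes the limit.

Suppose that to at least a $d^{-O(1)}$ proportion of the blocks $D$ we assign sets $D^*\subseteq D+B_2$ with $\vr(D^*)\ge aQ-o(1)$, and that no point lies in more than $e^{(h+o(1))d}$ of these sets. Comparing volumes in $B_{L+2}$ gives
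\begin{equation}\label{eq:count}
m_1^{-1/d}\ge e^{-h}Q-o(1).
\end{equation}

If $a\le0.487$, take $D^*=D+B_R$ with $R=\sqrt{4/7}$. Apply Lemma~\ref{many} with $s=1/8$ and $\ell=1$ to points of distinct blocks, so that the sum is empty. This allows $h=H(1/8)<0.02584$, and $e^{-h}(1+R/a)>2.487>C_*$. So we may assume that $a>0.487$.

\medskip\noindent\emph{Choosing the pieces.} Set
\[
N=\tfrac89e^{2H(1/3)}=1.16863\ldots,\quad v=\tfrac12-a^2,\quad q=\frac v{a^2},\quad\tau=\sqrt{\tfrac32(N/q-1)},\quad u=\tau\sqrt v,\quad W=\frac{u^2}{1+\tau^2}.
\]
Then $v\le0.263$, $1\le q\le1.1083$ and $\tau^2\le\frac32(N-1)<0.253$. It follows that $NW<1/16$.

Consider a block $D$, and place the origin at its centroid. Apply Lemma~\ref{couple} to $D$ and $-D$. As $D$ has diameter at most $1$, its variance is at most $v+o(1)$. By Markov's inequality, a subset $D'$ with $\vr(D')\ge a-o(1)$ lies in a ball $|x|^2\le v+o(1)$. For $y\in\R^d$ let
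\[
P_y=\{x\in D':u-1/d\le|y-x|\le u,\ |\ip x{y-x}|\le d^{-1/4}\}.
\]
Then $\int\vol(P_y)\,dy\ge\omega_d^2(au-o(1))^d$, and $P_y$ is empty unless $|y|^2\le v+u^2+o(1)$. So at least half of the integral comes from those $y$ with $\vr(P_y)\ge au/\sqrt{v+u^2}-o(1)$.

Sort these $y$ by the volume radius and the variance of $P_y$, each to within $1/d$. Keep the class $\mathcal Y_D$ that contributes most to the integral. Then keep only the blocks with the most common class, and pass to a further subsequence. We obtain constants $\alpha,w$ such that $\vr(\mathcal Y_D)\ge au/\alpha-o(1)$, and every $P_y$ with $y\in\mathcal Y_D$ has volume radius $\alpha+o(1)$ and variance $w+o(1)$.

The centroid $x_y$ of $P_y$ satisfies $|y-x_y|^2=u^2-w+o(1)$ and $\ip y{y-x_y}=u^2+o(1)$. The Cauchy--Schwarz inequality now gives $u^2-w\ge u^4/(v+u^2)$, which says that $w\le W$. Since balls minimise variance for a given volume, we conclude that
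\begin{equation}\label{eq:range}
W/q\le\alpha^2\le w\le W.
\end{equation}

Define $c>0$, $\ell$ and $R$ by
\[
w+c^2/2=N\alpha^2,\qquad\ell=1+c,\qquad R=\sqrt3\,\ell/2.
\]
Let $D^*$ be the union of the open balls of radius $R$ about the points $x_y$, $y\in\mathcal Y_D$. It contains $\mathcal Y_D+B_{R-\sqrt{u^2-w}-o(1)}$. By Brunn--Minkowski we may therefore take
\[
Q=\frac u\alpha+\frac{R-\sqrt{u^2-w}}a.
\]

\medskip\noindent\emph{Bounding the overlap.} We show that $h=H(1/3)$ is allowed. We first check that
\begin{equation}\label{eq:c}
c\ge2N\alpha^2\qquad\text{and}\qquad2(w-\alpha^2)\le3c^2.
\end{equation}
Put $p=N\alpha^2/W\in[N/q,N]$. As $\tau^2\le\frac32(p-1)$, we have $W=v\tau^2/(1+\tau^2)\le3v(p-1)/(2p)$. Hence $2Wp^2\le3vN(p-1)\le p-1$, and so $c^2\ge2W(p-1)\ge(2Wp)^2$. This is the first inequality. The second holds because $w\le q\alpha^2$ and $2(q-1)\le6(N-q)$.

Let $\Theta(r)=w+\max(r-1,0)^2/2$. We claim that
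\begin{equation}\label{eq:weight}
\log\frac{N\alpha^2}{\Theta(r)}\ge\frac12\Big(1-\frac{r^2}{\ell^2}\Big)\qquad\text{whenever }1-2(w-\alpha^2)\le r^2\le\ell^2.
\end{equation}
For $r\ge1$, the left side is at least $(c^2-(r-1)^2)/(2N\alpha^2)\ge\ell-r$ by \eqref{eq:c}, and the right side is at most $\ell-r$. For $r<1$, the left side is at least $c$, and by \eqref{eq:c} the right side is at most $c(1+2c)/(1+c)^2\le c$.

Suppose that a point lies in $n$ of the sets $D^*$. We get $n$ pieces of distinct blocks whose centroids lie in a ball of radius $R$. Apply Lemma~\ref{many} with $s=1/3$, and group the pairs in its sum into finitely many short intervals of distances. By \eqref{eq:sep}, all these distances are within $o(1)$ of the range in \eqref{eq:weight}. Lemma~\ref{few} applies because $N\alpha^2<1/16$. It shows that there are at most $ne^{o(d)}(\Theta(r)/\alpha^2)^{d/2}$ pairs within distance $r\le\ell$. A pair at distance $r$ has weight $\exp(\frac d4(1-r^2/\ell^2))$. Letting the lengths of the intervals tend to zero, we see from \eqref{eq:weight} that the sum is at most $ne^{o(d)}N^{d/2}$. As $\frac98N=e^{2H(1/3)}$, we obtain $n\le e^{(H(1/3)+o(1))d}$.

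\medskip\noindent\emph{Estimating $Q$.} By \eqref{eq:count} it remains to prove that
\[
Q\ge Q_*:=e^{H(1/3)}C_*=\sqrt3+\sqrt{(3N-1)/2}=2.8514\ldots.
\]
Put $\xi=\alpha\sqrt{q/W}\in[1,\sqrt q\,]$, $\zeta=1-w/W\ge0$ and $\tau_1=\sqrt{\frac32(p-1)}$. Then $\tau_1^2<0.253$ and $\tau_1^2-\tau^2=(\frac32+\tau^2)(\xi^2-1)$. In these variables,
\[
Q=\frac{\sqrt{q(1+\tau^2)}}{\xi}+\sqrt{\tfrac32(1+q)}+\frac{\tau\sqrt q}{\sqrt{1+\tau^2}}\,G,\qquad G=\sqrt{\tau_1^2+\tfrac32\zeta}-\sqrt{\tau^2+\zeta}.
\]
If $\tau_1\le\frac32\tau$, then $G$ is increasing in $\zeta$, so
\[
G\ge\tau_1-\tau\ge\frac{(\frac32+\tau^2)(\xi^2-1)}{\frac52\tau}\ge\frac{1+\tau^2}{\tau}\Big(1-\frac1\xi\Big).
\]
Hence $Q\ge\sqrt{(3N-q)/2}+\sqrt{3(1+q)/2}$. This expression increases with $q$ on our range and equals $Q_*$ at $q=1$.

If $\tau_1>\frac32\tau$, then $\tau^2<0.113$. Replacing $\tau_1$ by $\frac32\tau$ shows that $G\ge\tau/2$. Therefore
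\[
Q\ge\frac{1+\frac32\tau^2}{\sqrt{1+\tau^2}}+\sqrt{\tfrac32(1+q)}\ge1+0.91\,\tau^2+\sqrt{\tfrac32(1+q)}.
\]
With $\tau^2=\frac32(N/q-1)$, the last expression decreases with $q$ on our range. At $q=1.1083$ it exceeds $2.852>Q_*$.
\end{proof}

\section{Analytic arguments}\label{sec:ana}

In this section we prove Theorem~\ref{blocks}. We first widen the forbidden distance to an interval. We then replace large subsets by nearly connected sets, which cannot cross this interval. By \eqref{eq:lower}, we have $m_1\ge2.6^{-d}$ for large $d$. We use twice that independent random vectors in $B_r$ satisfy
\begin{equation}\label{eq:var}
\Var\ip X{X'}=\E\ip{X-\E X}{X'}^2+\E\ip{\E X}{X'-\E X'}^2\le r^2\big(\|\Cov X\|_{\rm op}+\|\Cov X'\|_{\rm op}\big).
\end{equation}

The first lemma uses the Fourier transform of the sphere, as do the earlier density bounds \cite{OV,D1}.

\begin{lem}\label{fourier}
Let $d$ be large, and let $A\subseteq\R^d$ be compact with no unit distance. If $X,X'\in A$ are independent with densities at most $K/\omega_d$, then for $0<\eta\le1/4$,
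\[
\PP\big(\big||X-X'|-1\big|\le\eta\big)\le K3^d(4\eta)^{d/4}.
\]
\end{lem}
\begin{proof}
Call the densities $f,f'$. The density of $|X-X'|$ is $d\omega_dr^{d-1}F(r)$, where
\[
F(r)=\int\widehat f(\xi)\overline{\widehat{f'}(\xi)}\,\Omega(2\pi r|\xi|)\,d\xi,\qquad\Omega(t)=c_d\int_{-1}^1e^{itx}(1-x^2)^{(d-3)/2}dx,\qquad c_d\le\sqrt d.
\]
Let $k=\lceil d/4\rceil$. Cauchy's estimate on a circle of radius $(1-|x|)/2$ bounds the $k$th derivative of $x^k(1-x^2)^{(d-3)/2}$ by $k!\,2^k3^{d/2}$. Integrating by parts $k$ times gives $|t^k\Omega^{(k)}(t)|\le2\sqrt d\,k!\,2^k3^{d/2}$. By Plancherel's theorem $\int|\widehat f\,\widehat{f'}|\le K/\omega_d$, so
\[
|F^{(k)}(r)|\le2\sqrt d\,k!\,4^k3^{d/2}K/\omega_d\qquad(r\ge1/2).
\]
As $A$ is compact, $F$ vanishes near $1$. By Taylor's theorem the probability is at most $2\sqrt d\,(5/4)^d3^{d/2}(4\eta)^kK$, which suffices.
\end{proof}

Next we observe a random point through Gaussian noise. That this leaves measures with small covariance is an idea from stochastic localisation \cite{Eldan}. Below, the constant in $O(\eps d)$ is absolute, while other implied constants may depend on $\eps$.

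\begin{lem}\label{gap}
For every $\eps\in(0,1/10)$ there is $\eta>0$ such that for all large $d$ there is a compact set $A\subseteq\{x:1<|x|^2\le1+\eps^2\}$ with $\vol(A)\ge e^{-O(\eps d)}m_1\omega_d$ and $|\ip xy-1|\ge\eta$ for all $x,y\in A$.
\end{lem}
\begin{proof}
Let $L=1/\eps$ and $q=L^2-1/2$. By averaging over translates, the shell $L-1/d\le|x|\le L$ contains a compact set $A_0$ with no unit distance and
\[
\vol(A_0)\ge m_1\omega_dL^d/(4L)\ge3^{-d}\omega_dL^d.
\]
Let $X$ be uniform on $A_0$. Add an independent centred Gaussian vector of covariance $(t/d)I$ to obtain $Y_t$, with density $p_t$ and entropy $h(t)$. The map $m(z)=\E[X\mid Y_t=z]$ has Jacobian matrix
\[
\Gamma_t(z)=(d/t)\Cov(X\mid Y_t=z)=I+(t/d)\nabla^2\log p_t(z).
\]
The standard formulae for entropy along the heat flow (see \cite{Villani}) give $h'\ge0$ and $h''(t)=-\E\|\Gamma_t(Y_t)-I\|^2/(2t^2)$, in the Hilbert--Schmidt norm. Also $h(t)\ge\log\vol(A_0)$ and $h(1)\le\frac d2\log(2\pi e(L^2+1)/d)$, so $h(1)-h(t)\le2d$. Taylor's formula at $1$ now yields
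\[
\int_0^1\E\|\Gamma_t(Y_t)-I\|^2\,\frac{dt}t\le4d.
\]
The integral of $1/(t\log(1/t))$ diverges at $0$. So for some $t_0=t_0(\eps)>0$ we can fix $t\in[t_0,\eps^3]$ with $\E\|\Gamma_t(Y_t)-I\|^2\le\eps^2d/\log(1/t)$.

Let $S$ be the compact set of all $z$ such that
\[
\|\Gamma_t(z)-I\|^2\le\frac{10\eps^2d}{\log(1/t)},\qquad\E\big[|X-z|^2\mid Y_t=z\big]\le10t,\qquad p_t(z)\ge\frac1{10\,\omega_d(2L)^d}.
\]
The second condition implies $|z|\le2L$, so $\PP(Y_t\in S)\ge7/10$. As $p_t\le1/\vol(A_0)$, we get $\vol(S)\ge\vol(A_0)/2$.

For $z\in S$, the law of $X$ given $Y_t=z$ has density at most $10\cdot6^d(d/(2\pi t))^{d/2}\le t^{-d}/\omega_d$. Its covariance has operator norm $O(d^{-1/2})$. Take independent samples $X,X'$ from these laws for $z,z'\in S$. By Lemma~\ref{fourier}, their distance is within $t^5$ of $1$ with probability at most $(3\sqrt2\,t^{1/4})^d=o(1)$. On the shell we have $|X-X'|^2-1=2(q-\ip X{X'})+o(1)$. Thus \eqref{eq:var} and Chebyshev's inequality give
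\[
|\ip{m(z)}{m(z')}-q|\ge t^5/3.
\]
Moreover $L^2-10t-o(1)\le|m(z)|^2\le L^2$.

Put $\Psi(z)=(1-t^6)m(z)+t^6z$. On $S$ we have $|\Psi-m|\le t^6$, so replacing $m$ by $\Psi$ changes inner products by at most $3Lt^6\le t^5/12$. The Jacobian matrix of $\Psi$ is positive definite everywhere, so $\Psi$ is injective. For $\gamma\ge0$, considering $\gamma\ge1/2$ and $\gamma<1/2$ separately shows that
\[
\log\big((1-t^6)\gamma+t^6\big)\ge-2|\gamma-1|-24\log(1/t)(\gamma-1)^2.
\]
Summing over the eigenvalues of $\Gamma_t$, we find that the Jacobian determinant is at least $e^{-O(\eps d)}$ on $S$. So we may take $A=q^{-1/2}\Psi(S)$ and $\eta=t_0^5/(4q)$.
\end{proof}

The next lemma produces the nearly connected sets, by smoothing an optimal transport map.

\begin{lem}\label{smooth}
For every $\kappa\in(0,1)$ there is $c>0$ with the following property in every dimension. For any Borel set $C\subseteq B_2$ of positive volume, there are random vectors $X,Y$ with $X$ uniform on $C$, and a Borel set $D$ with $\PP(Y\in D)\ge c$, such that:
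\begin{enumerate}
\item[(i)] $Y$ has density at most $e^{\kappa d}/\vol(C)$;
\item[(ii)] for every $y\in D$, the law of $X$ given $Y=y$ is a measure on $C$ with mean $y$ and covariance at most $\kappa I$;
\item[(iii)] any two points of $D$ are joined by a finite sequence in $D$ with steps of length at most $\kappa$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\gamma$ denote the standard Gaussian measure and its density. By the theorems of Brenier and McCann \cite{Brenier,McCann}, there is a convex function $\phi$ whose gradient pushes $\gamma$ to the uniform measure on $C$, and whose Alexandrov Hessian has determinant $\gamma(x)\vol(C)$ almost everywhere. Note that $|\nabla\phi|\le2$.

Expand $\phi=\sum\phi_n$ by Hermite degree and put $w_n=n\|\phi_n\|_2^2$, so that $\sum w_n\le4$. Let $J$ be large in terms of $\kappa$. By averaging, some $\sigma^2\in\{2^{-J-1},\dots,2^{-2J}\}$ satisfies
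\[
\Sigma:=\sum_{n\ge1}w_n\min\{n\sigma^2,(n\sigma^2)^{-1}\}\le16/J.
\]
Let $\rho=\sqrt{1-\sigma^2}$, and let $U,G$ be independent standard Gaussian vectors. Set
\[
y(u)=\E\nabla\phi(\rho u+\sigma G),\qquad U'=\rho U+\sigma G,\qquad X=\nabla\phi(U'),\qquad Y=y(U).
\]
The distributional Hessian of $\phi$ dominates the Alexandrov Hessian. So $\nabla y$ is positive definite, $y$ is injective, and concavity of $\log\det$ gives
\[
\log\det\nabla y(u)\ge d\log\rho+\E\log\big(\gamma(\rho u+\sigma G)\vol(C)\big)\ge\log\big(\gamma(u)\vol(C)\big)-2\sigma^2d.
\]
This proves (i).

For fixed $u$, define
\[
\psi(g)=\sigma^{-1}\big(\phi(\rho u+\sigma g)-\E\phi(\rho u+\sigma G)\big)-\ip{y(u)}g,\qquad r(u)^2=\E\psi(G)^2.
\]
The function $\psi$ is convex and $4$-Lipschitz. For a unit vector $\theta$, convexity gives $|\partial_\theta\psi(g)|\le|\psi(g)|+|\psi(g+\theta)|+|\psi(g-\theta)|$. By Cauchy--Schwarz, $\E|\psi(G\pm\theta)|\le\sqrt e\,r(u)$. Hence $\E(\partial_\theta\psi(G))^2\le20r(u)$, which means that $\Cov(X\mid U=u)\preceq20r(u)I$.

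The Hermite expansion gives
\begin{align*}
\E r(U)^2&=\sigma^{-2}\sum_{n\ge1}\|\phi_n\|_2^2\big(1-\rho^{2n}-n\sigma^2\rho^{2n-2}\big)\le\Sigma,\\
\E|y(U)-y(U')|^2&=2\sum_{n\ge2}w_n\rho^{2n-2}(1-\rho^{n-1})\le2\Sigma.
\end{align*}
In the first line the bracket is $\PP(\mathrm{Bin}(n,\sigma^2)\ge2)\le\min\{n^2\sigma^4,1\}$. In the second we used $\rho^{2n-2}\le(n\sigma^2)^{-1}$ and $1-\rho^{n-1}\le n\sigma^2$.

Let $S=\{u:20r(u)\le\kappa\}$. For large $J$, with probability at least $1/2$ we have $U,U'\in S$ and $|y(U)-y(U')|\le\kappa$. Split $y(S)$ into its finitely many classes connected by steps of length at most $\kappa$, and call their preimages $S_j$. Nelson's hypercontractive inequality \cite{Nelson} gives $\PP(U,U'\in S_j)\le\gamma(S_j)^{2/(1+\rho)}$. These probabilities sum to at least $1/2$, so some $j$ has $\gamma(S_j)\ge2^{-(1+\rho)/(1-\rho)}$. This is bounded below in terms of $J$ alone, and we take $D=y(S_j)$.
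\end{proof}

\begin{proof}[Proof of Theorem~\ref{blocks}]
Fix a small $\eps$, and take $A$ and $\eta\le\eps^2$ from Lemma~\ref{gap}. Call $\{x:\ip x\theta\ge1\}$ a \emph{cap} if $|\theta|=1$. Since $|x|^2\ge1+\eta$ on $A$, a net of directions shows that $e^{O(d)}$ caps cover $A$.

Repeatedly remove from what is left of $A$ its largest intersection with a cap, until half of the volume is gone. The volumes removed are non-increasing and fall into $O(d)$ dyadic ranges. Choosing the best range, we obtain disjoint sets $C_i\subseteq A$, $i\in I$, with the following properties. Each lies in a cap and has volume in $[V,2V]$. We have $|I|V\ge\vol(A)/O(d)$. Every cap meets $\bigcup C_i$ in volume at most $2V$.

Apply Lemma~\ref{smooth} to each $C_i$ with $\kappa=\eta^2/32$, obtaining $X_i,Y_i,D_i$. By (ii) and \eqref{eq:var}, all $y,y'\in\bigcup D_i$ satisfy $|\ip y{y'}-1|\ge\eta-\sqrt{8\kappa}=\eta/2$. By (iii), the sign of $\ip y{y'}-1$ is therefore constant on each $D_i\times D_j$. Write $i\sim j$ if it is positive. By convexity $D_i$ lies in a cap and in the ball $|y|^2\le1+\eps^2$. In particular $i\sim i$.

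Sort the points by $|y|^2$ into intervals of length $1/d$. After passing to compact subsets of the $D_i$ and keeping at least a $1/d$ proportion of $I$, we may assume that
\[
\PP(Y_i\in D_i)\ge\frac c{2d}\qquad\text{and}\qquad0\le|y|^2-1-\frac{s^2}2\le\frac1d\quad(y\in D_i),
\]
for a common $s$ with $\eta\le s^2\le2\eps^2$. For $y\in D_i$ and $y'\in D_j$ we then have
\[
|y-y'|<s\quad\text{if }i\sim j,\qquad|y-y'|^2\ge s^2+\eta\quad\text{if }i\not\sim j.
\]
Define $\alpha$ by $\omega_d\alpha^d=cVe^{-\kappa d}/(2d)$. The law of $Y_i$ given $Y_i\in D_i$ has density at most $1/(\omega_d\alpha^d)$, and we write $b_i$ for its mean. Thus $\vr(D_i)\ge\alpha$ and $|I|\alpha^d\ge e^{-O(\eps d)}m_1$.

\medskip\noindent\emph{Cliques of $\sim$ have size $O(d)$.} Let $K$ be a clique. Choose $i\in K$ uniformly, and sample $X_i$ given $Y_i\in D_i$. The resulting point of $B_2$ has density at most $2d/(cV|K|)$. Its mean $\bar b$ is the average of the $b_i$, so $|\bar b|^2\ge1+\eta/2$. It therefore lies in the cap with direction $\bar b$ with probability at least $\eta/5$. This probability is also at most $4d/(c|K|)$, which proves the bound.

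\medskip\noindent\emph{We have $\alpha>\sqrt3s/4$.} If $n$ points of a ball of radius $s/\sqrt2$ have squared distances at least $s^2+\eta$, then $\binom n2(s^2+\eta)\le n^2s^2/2$, so $n=O(1)$. By the clique bound and the Erd\H{o}s--Szekeres bound for Ramsey numbers, such a ball meets only $d^{O(1)}$ of the $D_i$. Brunn--Minkowski now gives $|I|(\alpha+s/\sqrt2)^d\le d^{O(1)}(1+2\eps)^d$. If $\alpha\le\sqrt3s/4$, it follows that $m_1\le e^{O(\eps d)}(1+4/\sqrt6)^{-d}$. As $1+4/\sqrt6>2.63$, this contradicts $m_1\ge2.6^{-d}$ for small $\eps$.

\medskip\noindent\emph{The relation $\sim$ is transitive.} Apply Lemma~\ref{couple} to the conditional laws above, reflecting one of them for the second of the following bounds:
\begin{align*}
|b_i|^2&\le1+s^2/2-\alpha^2+o(1),\\
\ip{b_i}{b_j}&\ge1+\eta/2+\alpha^2-o(1)&&\text{if }i\sim j,\\
\ip{b_i}{b_j}&\le1-\eta/2-\alpha^2+o(1)&&\text{if }i\not\sim j.
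\end{align*}
If $i\sim j$, $i\sim k$ and $j\not\sim k$, these give $|2b_i-b_j-b_k|^2\le3s^2-16\alpha^2-5\eta+o(1)<0$, which is absurd.

\medskip
So $\sim$ is an equivalence relation with classes of size $O(d)$. Keep one $D_i$ from each class and scale by $1/s$. We obtain a block system with $a=\alpha/s>\sqrt3/4$, $L=(1+\eps)/s\ge1/(2\eps)$ and $M(a/L)^d\ge e^{-O(\eps d)}m_1$. Finally, let $\eps$ tend to zero sufficiently slowly with $d$.
\end{proof}

\section{Concluding remarks}\label{sec:con}

For every girth and all large $d$, the largest chromatic number of a unit distance graph in $\R^d$ now lies between $2.486^d$ and $2.599^d$. We have not determined the correct base. The natural candidate is $3\sqrt3/2$, and this question is tied to two classical packing problems.

On the one hand, the number of blocks within distance $1$ of a point is at most the kissing number $k_d$. Taking $D^*=D+B_1$ in \eqref{eq:count} gives $m_1\le k_d(3+o(1))^{-d}$. So $3\sqrt3/2$ is the correct base if the greedy lower bound $k_d\ge(2/\sqrt3+o(1))^d$ is tight.

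On the other hand, the trimming construction of \cite{D2} turns bounds on $m_1$ into bounds on the sphere packing density $\Delta_d$.

\begin{prop}
$\Delta_d\le(1+o(1))\,1.654^d\,m_1(\R^d)$.
\end{prop}
\begin{proof}
Take a packing by balls of diameter $\ell=1.654$, and shrink each ball to a concentric open ball of diameter $1$. For every two centres at distance $r<2$, delete from both balls the points within distance $1/2$ of their bisector. What remains has no unit distance. Each deletion removes at most a proportion $(r(2-r))^{d/2}$ of a ball.

By \cite{KL}, spherical codes with angle $\theta\le\pi/3$ have at most $(2^{-0.599}/\sin(\theta/2))^{d+o(d)}$ points. Lifting to a hemisphere, we see that at most $(1.3205\,r/\ell)^{d+o(d)}$ centres lie within distance $r$ of a given one. The function $r\sqrt{r(2-r)}$ decreases on $[\ell,2]$, and $1.3205\sqrt{\ell(2-\ell)}<0.999$. So each ball loses an $o(1)$ proportion of its volume, and $m_1\ge(1-o(1))\ell^{-d}\Delta_d$.
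\end{proof}

Theorem~\ref{density} with base $3\sqrt3/2$ would thus give $\Delta_d\le0.637^d$ for large $d$. Even the base $2.515$ would beat $(\sqrt{e/2\pi}+o(1))^d$, the limit of the Cohn--Elkies linear programming bound determined by OpenAI. See \cite{Salmon} for this limit, and \cite{Beyond} for very recent work on passing it. Between $C_*$ and $2.515$ there may be room to improve Lemma~\ref{few}, whose proof uses no packing bound stronger than Rankin's.

\end{document}
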